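\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\setenumerate{label=\textnormal{(\arabic*)}}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\can}{can}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\pp}{\mathfrak p}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}

\begin{document}

\title[The Dixmier conjecture and orders of operators]{The Dixmier conjecture and the orders of operators with commutator one}
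\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P$ and $Q$ be ordinary differential operators with algebraic coefficients such that $[P,Q]=1$. We prove that if neither order divides the other, then the orders are $2k$ and $k(2k-1)$ for some $k\ge 2$, or else $10$ and $15$. All these cases occur with Laurent polynomial coefficients. None of them occurs for monic operators with rational coefficients. In particular, the bound $B\ge 15$ of Guccione, Guccione and Valqui for counterexamples to the Dixmier conjecture can be replaced by $B=\infty$.
\end{abstract}

\maketitle

\section*{Introduction}

Let $K$ be a field of characteristic zero and let $W$ be the first Weyl algebra over $K$, with generators $X,Y$ satisfying $[Y,X]=1$. The Dixmier conjecture~\cite{D} says that any $P,Q\in W$ with $[P,Q]=1$ generate $W$. Let $B$ be the least value taken, on the counterexamples, by the greatest common divisor of the total degrees of $P$ and $Q$. Guccione, Guccione and Valqui proved $B\ge 15$ in~\cite{GGV2}, and $B>15$ in the published paper~\cite{GGV1}. Zheglov's preprint~\cite{Z} presents a proof of the conjecture by means of normal forms; we make no use of it.

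The proofs in~\cite{GGV1,GGV2} take place in the algebras $W^{(l)}=K[X^{\pm 1/l}][Y]$. These are contained in the algebra $\mathcal W:=\overline{K(X)}[Y]$ of differential operators with algebraic coefficients. It is natural to ask which pairs with commutator one exist there. We write $\ord$ for the degree in $Y$. If $0<\ord P$ and $\ord P$ divides $\ord Q$, then the order of $Q$ can be lowered by subtracting a multiple of a power of $P$. So the question concerns orders that do not divide each other. Kanel-Belov and Fedorov~\cite{KF} have recently excluded the orders $(2,3)$ by a residue computation. We determine all the possible orders.

\begin{thmA}
Let $0<p<q$ be integers such that $p\nmid q$.
\begin{enumerate}
\item There exist $P,Q\in\mathcal W$ of orders $p$ and $q$ with $[P,Q]=1$ if and only if
$$
(p,q)=\bigl(2k,\,k(2k-1)\bigr)\ \text{ for some $k\ge 2$,}\qquad\text{or}\qquad (p,q)=(10,15).
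$$
Each of these cases occurs in $W^{(1)}$.
\item In no such pair is $P$ an element of $K(X)[Y]$ with constant leading coefficient.
\end{enumerate}
\end{thmA}

\begin{corB}
Every endomorphism of $W$ is an automorphism. That is, $B=\infty$.
\end{corB}

In Section~1 we cut the Newton polygon repeatedly, as in~\cite{GGV2}, using a polynomial $F$ that goes back to Joseph~\cite{J}. The last cut produces a Davenport--Zannier pair of polynomials, and hence a weighted plane tree~\cite{APZ}. At that stage only leading terms have been used.

To go further we use the convergence of the coefficients, through the Stokes phenomenon of the system $P\psi=\lambda\psi$, $\partial_\lambda\psi=Q\psi$. This system is classical in the theory of the string equation~\cite{Mo,Sc}. Our main tool is Proposition~\ref{key}, which reads linear relations among Stokes data from the tree. Section~3 shows that it applies to $(P,Q)$. In Section~4 we prove that only the stars and one further tree are compatible with these relations. In Section~5 we show that no branching can precede the last cut. Section~6 contains the examples.

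\section{Preliminaries}

Let $\mathcal K$ be the field of convergent Puiseux series at $x=\infty$ over $\CC$, and let $\partial:=d/dx$. In Sections~1--5 we assume that
\begin{equation}\label{standing}
\begin{gathered}
P,Q\in\mathcal K[\partial]\text{ are monic},\qquad [P,Q]=1,\\
\ord P=ad,\qquad \ord Q=bd,\qquad 2\le a<b,\qquad \gcd(a,b)=1.
\end{gathered}
\end{equation}

Any pair as in Theorem~A can be brought to this form. It is defined over a finitely generated field, so we may take $K=\CC$. Multiplying the derivation by an algebraic function, we make $P$ monic. If a pseudodifferential operator $M$ of order $j>1-p$ satisfies $[P,M]=1$, then its leading coefficient is constant, and subtracting a multiple of $P^{j/p}$ lowers its order. Starting from $Q$ we reach an operator of order $1-p$, whose leading coefficient $y$ satisfies $py'=1$. We take the algebraic function $py$ as the variable $x$. A rescaling makes $Q$ monic too. If the leading coefficient of $P$ was constant, only the rescaling is needed.

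A \emph{point} is a pair $\pp=(\varphi,\kappa)$, where $\kappa\in\QQ_{>0}$ and $\varphi$ is a finite sum of terms $cx^{\kappa'}$ with rational $\kappa'>\kappa$. Put $\xi:=x^\kappa$ and $\partial_\pp:=e^{\varphi}\frac{d}{d\xi}e^{-\varphi}$. For $L=\sum a_i\partial_\pp^i\ne0$, let $v_\pp(L):=\max\deg a_i$, and let $\ell_\pp(L)\in\CC[\eta]$ be the coefficient of $x^{v_\pp(L)}$ in $\sum a_i\eta^i$. We often omit $\pp$. Under products, $v$ is additive and $\ell$ is multiplicative. Moreover $v([L,M])\le v(L)+v(M)-\kappa$, and the coefficient in this degree is
$$
\{L,M\}:=\kappa^{-1}\bigl(v(M)\,\ell(L)'\ell(M)-v(L)\,\ell(L)\ell(M)'\bigr).
$$

The points $(\varphi+\eta_0\xi,\kappa')$ with $\kappa'<\kappa$ lie \emph{below $\pp$ in the direction $\eta_0$}. Along them $v(L)$ is a continuous piecewise linear function of $\kappa'$, and $\ell(L)$ is a monomial except at the breaks. The slope just below $\pp$ is the multiplicity of $\eta_0$ in $\ell_\pp(L)$. The slope just above any point is $\deg\ell(L)$.

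\begin{lemma}\label{ode}
Let $\epsilon\in\QQ_{>0}$, let $R$ be a nonconstant polynomial, and let $F$ be a rational function such that
\begin{equation}\label{eqF}
\epsilon FR'/R=1+F'.
\end{equation}
Then $F$ is a polynomial with simple roots $\eta_i$, among which are all the roots of $R$. If $\delta_i\ge0$ is the multiplicity of $\eta_i$ in $R$, then $1/F'(\eta_i)=\epsilon\delta_i-1$. If $\deg F\ge2$, then $\deg F=\epsilon\deg R$, and $\epsilon\delta_i>1$ for some $i$.
\end{lemma}

\begin{proof}
A pole of $F$ of order $k$, at a point of multiplicity $\delta$ in $R$, would give $\epsilon\delta=-k$. The assertions on the roots and on the degree follow by comparing the two sides of~\eqref{eqF} locally. For the last one use $\sum 1/F'(\eta_i)=0$.
\end{proof}

We call $\pp$ \emph{major} if, for some $\nu$ and $\delta$,
$$
v(P)=a\nu,\quad v(Q)=b\nu,\quad \deg\ell(P)=a\delta,\quad \deg\ell(Q)=b\delta,\quad \kappa\delta>\nu .
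$$
Since $[P,Q]=1$, we then have $\kappa\le(a+b)\nu$. If equality holds, we call $\pp$ \emph{final}. At a final point $\{P,Q\}=1$, so $\ell(P)$ has simple roots and~\eqref{eqF} holds with
\begin{equation}\label{finaltriple}
R=\ell(P),\qquad F=\tfrac{a}{a+b}\,\ell(P)\ell(Q),\qquad \epsilon=\tfrac{a+b}{a}.
\end{equation}
At any other major point $\{P,Q\}=0$. There we write $\ell(P)=R^a$, so that $\ell(Q)\in\CC^\times R^b$, and we set $\epsilon:=\kappa/\nu$.

The point $(0,\kappa)$ is major for $\kappa\gg0$; we call it the \emph{top}. A \emph{descent} is obtained by repeating the following step. From a nonfinal major point, go down in the direction of a root of $R$ with $\epsilon\delta_i>1$, until a break of $v(P)$ or $v(Q)$, or a final point, is reached. All the points visited are major, because $\kappa\delta-\nu$ is constant during a step. A descent is \emph{unbranched} if $\delta$ is constant along it.

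\begin{proposition}\label{descent}
Every descent can be continued until it reaches a final point, after finitely many steps.
\end{proposition}

\begin{proof}
We first show, following Joseph, that~\eqref{eqF} has a solution at each nonfinal major point. On the algebra generated by $P$ and $Q$, the map $[P,-]$ is locally nilpotent with kernel $\CC[P]$, and $v(L)\ge v([P,L])-v(P)$. Hence $v$ takes $O(n)$ values on the span of the $P^iQ^j$ with $i,j\le n$. If $\{P,L\}=0$, then $v(L)$ determines $\ell(L)$ up to a scalar. Counting dimensions, we find $L$ with $\{P,L\}\ne0$. Applying $[P,-]$ repeatedly, we may also assume that $\{P,[P,L]\}=0$. Then $F:=a\,\ell(P)\ell(L)/\bigl(\epsilon\,\ell([P,L])\bigr)$ satisfies~\eqref{eqF}.

By Lemma~\ref{ode} there is a root with $\epsilon\delta_i>1$; if $\deg F=1$, it is the only root of $R$. While $\delta$ is unchanged, $\kappa$ stays above the positive constant $(\kappa\delta-\nu)/\delta$. Hence each step ends. The integer $\delta$ drops only finitely often. At a break where it does not drop, $R$ has a single root, which is nonzero, so $\ell(P)$ has two consecutive nonzero coefficients. Then $\kappa$ belongs to any group $\frac1l\ZZ$ that contains the exponents of $\varphi$ and of the coefficients of $P$. So there are finitely many steps.
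\end{proof}

We will prove in Section~4 that $a=2$. In that case more can be said.

\begin{proposition}\label{twocases}
Assume $a=2$. After subtracting from $Q$ a polynomial in $P$ of order less than $bd$, there is a monic polynomial $g$ such that, with $H:=PQ^2-g(P)^2$, one of the following holds.
\begin{enumerate}
\item There is an unbranched descent from the top to a final point.
\item A descent from the top passes through a nonfinal point $\pp_2$ with $\epsilon\notin\ZZ$ and the following properties. Below $\pp_2$, every descent is unbranched. At $\pp_2$ and along these descents, $v(H)=v(Q)+\kappa$. At the nonfinal ones among these points, $F:=\ell(H)/(\epsilon\,\ell(Q))$ satisfies~\eqref{eqF}, with $\deg F\ge2$ at $\pp_2$ and $\deg F=1$ below it.
\end{enumerate}
\end{proposition}

\begin{proof}
Make the choices that minimize $\ord H=:\gamma d$. Then $\gamma<2b+2$. Since $[P,H]=2PQ$, we have $\ord H\ge bd+1$ and $v(H)\ge v(Q)+\kappa$. If the last inequality is strict, then $\{P,H\}=0$. If it is an equality at a nonfinal major point, then $F$ satisfies~\eqref{eqF}. As $F$ has a simple zero at each root of $R$, the equality persists during the next step. If the step ends at a nonfinal point, then $\deg F=1$ there, and $R$ has a single root. Thus, once equality holds, it holds for the rest of the descent, which is unbranched.

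If $\ord H=bd+1$, then the leading coefficient of $H$ has degree one in $x$. Equality holds at the top, and we are in case~(1).

Otherwise the leading coefficient of $H$ is constant. Then $\gamma\notin\ZZ$, since adding $cP^i$ to $g(P)$ or to $Q$ changes $H$ in order $(b+1+2i)d$ or $(b+2+2i)d$, respectively. Along a descent from the top, $v(H)=\gamma\nu$ and $\deg\ell(H)=\gamma\delta$ until equality is reached. The quotient $\kappa/\nu$ varies continuously from near $1/d$ to $b+2$. So equality is reached at a nonfinal point with $\epsilon=\gamma-b$, and there $\deg F=\epsilon\delta>1$.
\end{proof}

\section{Stokes structures and trees}

\subsection*{Stokes structures}

A \emph{Stokes structure} on a finite dimensional space $V$, with a finite set of \emph{exponents} $s\in\CC$, is a family of subspaces $V_{\theta,\rho}$, $\theta,\rho\in\mathbb R$, such that locally in $\theta$ there is a decomposition $V=\bigoplus V_s$ with
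$$
V_{\theta,\rho}=\bigoplus_{\re(se^{-i\theta})<\rho}V_s .
$$
Such a decomposition exists on every interval of length less than $\pi$. The graded pieces form local systems on $\mathbb R$, which we regard as vector spaces $\gr_sV$. If a single exponent $s$ maximizes $\re(se^{-i\theta})$, we have the \emph{top projection} $V\to\gr_sV$ in the direction $\theta$.

Our structures come with a monodromy, that is, an automorphism of $V$ shifting $\theta$ by $2\pi k$ for some $k\ge1$. The direct sum $\widetilde V$ of the translates of $V$ by $0,2\pi,\dots,2\pi(k-1)$ has period $2\pi$. By an \emph{endomorphism} we mean a linear map preserving all the $V_{\theta,\rho}$. It need not commute with the monodromy.

We use the topological Laplace transform; see \cite{Ma}, \cite[\S2.3]{KKP}, \cite[Chapter~7]{Sa} and \cite[Theorem~1.1]{YZ}. It is an equivalence between Stokes structures $\widetilde V$ of period $2\pi$ and constructible sheaves $\cF$ on $\CC$ with $H^*(\CC,\cF)=0$, with the following properties.
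\begin{itemize}
\item[-] The singular points of $\cF$ are the exponents, and $\widetilde V_{\theta,\rho}$ is the space of sections over the half plane $\re(se^{-i\theta})\ge\rho$.
\item[-] The vanishing cycles of $\cF$ at $s$, taken in the direction $\theta$, are $\gr_s\widetilde V$.
\item[-] The sections over a simply connected domain inject into a generic stalk. Their codimension is $\sum\dim\gr_s\widetilde V$, summed over the exponents in the domain.
\end{itemize}

A structure \emph{refines} another one if its exponents lie in small discs around the exponents of the latter, and the two have the same $V_{\theta,\rho}$ whenever the line $\re(se^{-i\theta})=\rho$ misses the discs. By the properties above, the sheaf of the coarse structure is the direct image of the sheaf of the fine one under the map that collapses the discs. On each disc, the quotient of the fine sheaf by its constant sections is the sheaf of the structure induced on $\gr_sV$. A family of structures is \emph{continuous} if each member is refined by the nearby ones, with arbitrarily small discs.

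A \emph{path from $s$} is a simple smooth path from the exponent $s$ to infinity that avoids the other exponents and has an asymptotic direction. We always fix a continuous argument of its tangent, and call the limit of this argument the \emph{final argument}.

\begin{lemma}\label{can}
Let $\gamma$ be a path from $s$ with final argument $\theta$.
\begin{enumerate}
\item Continuation along $\gamma$, followed by passage to the vanishing cycles, gives a map $\widetilde V\to\gr_s\widetilde V$ that respects the $k$ summands. Its restriction $\can_\gamma\colon V\to\gr_sV$ is surjective and commutes with all endomorphisms.
\item There is a subspace $M_\gamma\subseteq V$, stable under all endomorphisms, with the following property. Let $\gamma'$ be a path with final argument in $[\theta,\theta+2\pi]$, which either coincides with $\gamma$ as a set or meets it at most at $s$. Then $\can_{\gamma'}|_{M_\gamma}$ is bijective if $\gamma'$ starts at $s$, and is zero otherwise.
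\end{enumerate}
\end{lemma}

\begin{proof}
A linear map that preserves the filtrations at two generic directions less than $\pi$ apart preserves those in between, as one sees from a decomposition on that interval. Hence the endomorphisms do not change in a continuous family with a constant number of exponents.

Move $\cF$ by an isotopy of $\CC$, preserving the directions at infinity, until $\gamma$ is a ray and $s$ is the top exponent in its direction. This gives such a family on $\widetilde V$, and at its end the map in~(1) is a top projection. Since the projections onto the $k$ summands are endomorphisms of $\widetilde V$, item~(1) follows.

The sections of $\cF$ over $\CC\setminus\gamma$ are those which extend, along paths in $\CC\setminus\gamma$, to all the other exponents. They form a space of dimension $\dim\gr_s\widetilde V$. If one of them extends to $s$, it is a global section, and so it is zero. By~(1) this space is the sum of its intersections with the summands. Let $M_\gamma$ be its intersection with $V$.
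\end{proof}

In particular, if the exponents are close to the vertices of a regular $\delta$-gon, then the top projections in $\delta$ consecutive vertex directions give an isomorphism $V\to\bigoplus\gr_sV$. Suppose moreover that $\dim V=\delta$ and that the structure moves in a closed family, with monodromy $\tau$, in which the polygon turns by $2\pi/\delta$. We call the nonzero multiples of the top projections \emph{radial forms}. Up to scalars they are the forms $u\tau^j$, where $u$ is any one of them, and consecutive values of $j$ correspond to consecutive vertices. Hence $u$ is cyclic for $\tau$.

\subsection*{The tree}

Fix a solution $(R,F,\epsilon)$ of~\eqref{eqF} with $N:=\deg F\ge2$. Write $\epsilon=A/n$ in lowest terms and put $e:=N-1$. Note that $A\mid N$. Multiply $R$ by a constant so that $\beta:=F^n/R^A$ satisfies $\beta(\infty)=1$.

By~\eqref{eqF}, $\beta'/\beta=-n/F$. So $\beta$ ramifies only at its zeros, at its poles, and at $\infty$, where the index is $e$. Consequently the graph $\beta^{-1}([-\infty,0])$ has an outer face with $2e$ sides, and its other faces are bigons. Merging parallel edges, we obtain a plane tree with positive integral weights on its edges. Its vertices are the $N$ roots of $F$. The \emph{valency} of a vertex is the total weight of its edges. The poles of $\beta$ are \emph{black}, with valency $A\delta_i-n$. The zeros are \emph{white}, with valency $n-A\delta_i$.

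The outer face has $e$ corners at black vertices, which we simply call \emph{corners}. We number them counterclockwise by $l\in\ZZ$, so that $l$ and $l+e$ are at the same place. Let $\eta(l)$ be the vertex of the corner $l$. If $l\le l'$ and $\eta(l)=\eta(l')$, the \emph{angle} $\alpha$ from $l$ to $l'$ is the total weight of the edges at that vertex passed in between. The branches passed contain $l'-l$ vertices, and $\alpha$ is the sum of their white valencies minus the sum of their black ones. Thus
\begin{equation}\label{congr}
\alpha\equiv n(l'-l)\pmod A .
\end{equation}

From the corner $l$ an arc $\gamma_l$ of $\beta^{-1}((1,\infty))$ runs to infinity. Put $\zeta:=R^\epsilon$ and $c:=F/\zeta$, so that $c^n=\beta$ and $dc/d\eta=-1/\zeta$. Choose $\arg R$ on $\gamma_0$ so that $c>0$ there, and continue it around infinity to each $\gamma_l$. Then $c$ decreases from $\infty$ to $1$ along $\gamma_l$. We take $\arg\zeta-2\pi l$ as the argument of the tangent of $\gamma_l$. The final arguments satisfy $\vartheta_l=\vartheta_0+2\pi l/e$. Let $\vartheta^0_l$ be the initial argument.

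\begin{definition}
A \emph{family of type $(R,F,\epsilon)$} is a continuous family of Stokes structures on $V$, parametrized by $\log z$, whose exponents, with multiplicities, are the numbers $\eta+F(\eta)$ with $R(\eta)=z$. It comes with an automorphism $T$, commuting with the monodromy in $\theta$, which carries the structure at $ze^{2\pi i}$ to the structure at $z$.
\end{definition}

For small $|z|$ the structures refine a \emph{limit structure}. Its exponents are the roots $\eta_i$ of $R$, its graded pieces $\Phi_{\eta_i}$ have dimension $\delta_i$, and $T$ is an endomorphism of it. Write $\can_l$ and $M_l$ for $\can_{\gamma_l}$ and $M_{\gamma_l}$. The exponents induced on $\Phi_{\eta_i}$ form a small, nearly regular $\delta_i$-gon. Let $u_l$ be the radial form on $\Phi_{\eta(l)}$ in the direction $\vartheta_l^0$, for $\epsilon\arg z=\vartheta_l^0+2\pi l$.

A radial form does not change if $\theta$ increases by $t$ while $\arg z$ increases by $\delta_it$. If the angle from $l$ to $l'$ is $\alpha$, then $\vartheta^0_{l'}-\vartheta^0_l=2\pi\alpha/(A\delta_i-n)$. Writing $\sim$ for equality up to a nonzero scalar, we obtain
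\begin{equation}\label{index}
u_{l'}\sim u_l\,T^{(n(l'-l)-\alpha)/A}.
\end{equation}

For large $|z|$ the exponents form $n$ clusters, around the $n$ values of $z^\epsilon$. Those near $\zeta=z^\epsilon$ are $\zeta+\frac{N}{N-1}\eta+O(1)$, so they form a nearly regular polygon with $N/A$ vertices. Let $G$ be the graded piece of this cluster, and let $\tau$ be its monodromy when $\arg z$ changes by $2\pi n$. Along the line $\epsilon\arg z=\theta+2\pi l$ this cluster is on top, which gives a surjection $\pi_l\colon V\to G$. Let $\phi_l\in V^*$ be the top projection at the point $\theta=\vartheta_l$ of this line.

The top projection at its point $\theta=\vartheta_{l+Ai}$ is $\phi_{l+Ai}T^{-ni}$. As $i$ varies, these come from consecutive radial forms on $G$. So, orienting $\tau$ suitably,
\begin{equation}\label{rec}
\phi_{l+Ai}T^{-ni}\sim u\,\tau^i\pi_l\qquad(i\in\ZZ),
\end{equation}
where $u$ is a radial form on $G$ depending on $l$.

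\begin{proposition}\label{key}
In every family of type $(R,F,\epsilon)$ we have $\phi_l\sim u_l\circ\can_l$ for all $l$.
\end{proposition}

\begin{proof}
It suffices to show that the two maps have the same kernel. By Lemma~\ref{can} we may do this for the corresponding maps on $\widetilde V$. We use the basic properties of microsupports from~\cite[\S\S5.4, 8.4 and~8.6]{KS}.

\smallskip
\emph{Step 1: a sheaf in two variables.} The sheaves of the members of the family form a sheaf $\cF$ on $\CC^\times\times\CC$, constructible with respect to the curve $\Gamma:=\{(R(\eta),\eta+F(\eta))\}$. By~\eqref{eqF}, in the coordinates $(\zeta,s)$ the tangent to $\Gamma$ at the point with parameter $\eta$ is $s=\eta+c(\eta)\zeta$, even at a cusp. So $dz$ is not a limit of conormals of $\Gamma$. Since nearby members of the family are related by collapsing discs, $\cF$ has no vanishing cycles for the function $z$. Therefore the microsupport of $\cF$ contains no cotangent fibre. It lies in the union of the zero section and the conormal variety of $\Gamma$.

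\smallskip
\emph{Step 2: its Radon transform.} Put $z=w^n$ and $\zeta=w^A$. Parametrize $\gamma:=\gamma_l$ by the value of $c$, and let
$$
\Delta:=\{(c,\gamma(c')):\ c_0\le c\le c_1,\ c_2\le c'\le c\}.
$$
Here $c_1$ is large, $c_0>1$ is close to $1$, and then $c_2\in(1,c_0)$ is chosen close to $1$. For $(c,\eta)$ near $\Delta$ consider the line $s=\eta+cw^A$. It misses $\Gamma$ for small $|w|$, because $R(\eta)\ne0$, and for large $|w|$, because $c^n\ne1$. Restrict $w$ to a large closed annulus and let $\mathcal H_{c,\eta}$ be the first cohomology group of $\cF$ on the line.

These groups are the stalks of a cohomology sheaf of a proper direct image. By Step~1, only tangent lines contribute to the microsupport of this direct image. They form the smooth curve $c^n=\beta(\eta)$, and the contribution is its conormal bundle. So $\mathcal H$ is locally constant on this curve and on its complement. The curve meets $\Delta$ exactly in the side $c'=c$.

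\smallskip
\emph{Step 3: a path on the line.} For $(c,\eta)\in\Delta$, let $s$ run along $\gamma$ from $\eta$ to infinity and put $\zeta=(s-\eta)/c$, with $\arg\zeta$ starting at $\epsilon\arg R(\eta)$. This defines a path $\Lambda_{c,\eta}$ on the line, from $w=0$ to $w=\infty$. We claim that on the other three sides of $\Delta$ it misses $\Gamma$, except near the two tangencies.

If $|\eta|$ is large, then $|s|\ge c|\zeta|+(1-o(1))|\eta|$ on $\Lambda_{c,\eta}$. The exponents over $\zeta$ have modulus at most $|\zeta|+C|\zeta|^{1/N}+O(1)$, where $C$ is such that the branch parametrized by $\gamma$ asymptotically attains the bound. This settles the side $c'=c_2$.

If $c$ is large, we use instead that the exponents lie within $O(|\zeta|^{\sigma_0}+|\zeta|)$ of the roots of $R$, for some $\sigma_0\in(0,1)$. Since $|\zeta|=O\bigl((1+|s|)/c\bigr)$ on the path, it can meet $\Gamma$ only when $s$ and $\eta$ are close to $\eta(l)$. There $|s-\eta(l)|\ge(1-o(1))\bigl(|\eta-\eta(l)|+c|\zeta|\bigr)$, while the nearby exponents are at distance $(C'+o(1))|\zeta|^{1/(\epsilon\delta)}$ from $\eta(l)$. Here $\delta$ is the multiplicity of $\eta(l)$ in $R$.

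Put $y:=s-\zeta$ and $\sigma:=1/N$ for $c=c_0$. Put $y:=s-\eta(l)$ and $\sigma:=1/(\epsilon\delta)$ for $c=c_1$. In both cases $0<\sigma<1$. Rescale $\zeta$ and $y$ so that the point of tangency is $(1,1)$. In the limit the cluster, the lines and the path become
$$
y=\zeta^\sigma,\qquad y=\sigma\zeta+t\quad(t\ge1-\sigma),\qquad \zeta>0 .
$$
The quotient $(\sigma\zeta+t)/\zeta^\sigma$ is greater than $1$ except at the tangency, and it tends to infinity outside compact sets of $(\zeta,t)$. With the estimates above, this proves the claim. It also shows that, shortly before the tangency, the path passes exactly once between the two points of $\Gamma$ that are about to merge.

\smallskip
\emph{Step 4: comparison of the two ends.} Let $\psi\in\widetilde V$. Continue it from $s=\infty$, in the direction $\vartheta_l$, to a section of $\cF$ along $\Lambda_{c,\eta}$. The Poincar\'e dual of this path with coefficients is an element of $\mathcal H_{c,\eta}$, which varies continuously along the three sides. It extends to a section of $\mathcal H$ on the simply connected set $\Delta\setminus\{c'=c\}$. By Step~2, this section extends to the side $c'=c$ at one end if and only if it does so at the other.

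At either end let $o\in\Gamma$ be the point of tangency. The obstruction to extending lies in the first cohomology of a small disc containing the two merging points. On this disc $\cF/\cF_o$ is a local system extended by zero at the two points, and its first cohomology is computed by the segment joining them. By Step~3 the obstruction is therefore the class of $\psi$ modulo $\cF_o$.

For $c=c_0$ the path stays outside a disc containing all the exponents, so this class is $\phi_l(\psi)$. For $c=c_1$ the section has been continued along $\gamma$ in the limit structure, and then radially to the small polygon, so the class is $u_l\can_l(\psi)$.
\end{proof}

\section{The Stokes structures associated with a pair}

Since $[P,Q]=1$, the equations
\begin{equation}\label{lax}
P\psi=\lambda\psi,\qquad \partial_\lambda\psi=Q\psi
\end{equation}
define a flat connection for large $|x|$ and all $\lambda$. We study it on \emph{regions} of two kinds:
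$$
\text{(I)}\ \ |x|\gg0,\ \lambda x^{-\mu}\in\Omega;\qquad\qquad
\text{(II)}\ \ |x^{\mu_1}/\lambda|\ll1,\ |\lambda/x^{\mu_2}|\ll1 .
$$
Here $\Omega$ is a disc, and $\mu>0$ and $0<\mu_1<\mu_2$ are rational. In case~(I) the coordinates are a root of $1/x$ and $\lambda x^{-\mu}$. In case~(II) they are suitable roots of the two monomials. The \emph{centre} of a region is the centre of the coordinate polydisc. \emph{Formal functions} are obtained from holomorphic functions of the coordinates by completing along $x=\infty$ and allowing poles there.

A \emph{system} is a flat bundle $E$ on a region, together with a formal integrable connection $\widehat E$ and frames of $E$ on small sectors. We require that the connection matrices in these frames be asymptotic to those of $\widehat E$, and that the transition matrices be asymptotic to the identity. We freely multiply all the solutions by a scalar exponential, and call this a \emph{twist}. The next lemma is the classical splitting theorem of Hukuhara and Sibuya~\cite{Si}, with the uniformity that we need.

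\begin{lemma}\label{split}
Let $E$ be a system and let $V$ be its space of multivalued solutions. Let $D=x\partial_x+\mu'\lambda\partial_\lambda$ be a vector field whose forward flow preserves the region, and let $m$ be a monomial with $|m|\ge|x|^\varepsilon$ there, for some $\varepsilon>0$. Suppose that along the orbits of $D$ the system reads $d\Psi/dm=C\Psi$, where $C$ has no pole. After shrinking the region around its centre, the following assertions hold.
\begin{enumerate}
\item $\widehat E=\bigoplus\widehat E_s$, where $s$ runs over the eigenvalues of $C$ at the centre.
\item $V$ has a Stokes structure with these exponents. If the line $\re(se^{-i\theta})=\rho$ keeps a prescribed distance from them, then $V_{\theta,\rho}$ consists of the solutions that are $O(e^{\rho|m|})$ along the flow at $\arg m=-\theta$. It is also the only flat subbundle there that is asymptotic to the sum of the corresponding $\widehat E_s$.
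\item Each $\gr_s$ is a system with formal part $\widehat E_s$.
\item The construction is compatible with flat subbundles that are asymptotic to formal summands, and with the quotients by them.
\end{enumerate}
If $C$ is constant along $x=\infty$ in a region of kind~\textnormal{(I)}, then $\Omega$ need not be shrunk.
\end{lemma}

\begin{proof}
Item~(1) is the usual block diagonalization in powers of $1/m$. There are no nonzero $D$-horizontal formal maps between different blocks, so the decomposition is also compatible with the second derivation. By the Borel--Ritt theorem we may assume that, on a sector, $C$ is close to a constant matrix and is block diagonal up to $O(|x|^{-\infty})$.

Fix $\theta$ and $\rho$, and consider the parallel rays of direction $-\theta$ in the $m$-plane. By the roughness of exponential dichotomies~\cite[Lecture~4]{Co}, the solutions that are $O(e^{\rho|m|})$ along them form the graph of a matrix. This matrix is the fixed point of a contraction given by integrals from infinity. So it is holomorphic in both variables, it is uniformly $O(|x|^{-\infty})$, and it does not change under small changes of $\theta$.

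A transversal covariant derivative of such a solution is again one, because the connection matrices have moderate growth. Hence the graph is flat. Any flat subbundle with the same asymptotics has the same growth, and so coincides with it.

At a direction $\theta_0$ where several exponents tie, the steps of the filtration at $\theta_0$ are common to both sides. On their quotients, the flags given by slightly larger and slightly smaller $\theta$ are asymptotic to opposite flags on a common sector. They are therefore transverse. This gives the local decomposition in~(2) and the gluing in~(3). Item~(4) follows from the description by growth and a count of dimensions.
\end{proof}

Let $\pp$ lie on a descent from the top, and put $\mu:=v_\pp(P)$. Take a region of kind~(I) with $\Omega$ a large disc around $0$. We give $\lambda$ degree $\mu$, so it does not affect $\ell_{\pp'}(P-\lambda)$ at the points $\pp'$ above $\pp$.

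At the first break $\pp'=(\varphi',\kappa')$, twist by $e^{-\varphi'}$ and use the basis $\partial^i_{\pp'}\psi$. Lemma~\ref{split} applies with $D=x\partial_x$ and $m=x^{\kappa'}$, because $C$ tends to the companion matrix of $\ell_{\pp'}(P)$. Keep the graded piece of the root followed by the descent. Formally it is defined by a right factor of $P-\lambda$. The leading form of the cofactor does not vanish at that root, and so it is constant at all the lower points. Hence we can repeat the construction at the next break.

We arrive at a system $E_\pp$ of rank $\deg\ell_\pp(P)$. Let $\Psi:=(\partial_\pp^i\psi)_i$. For an operator $L$, define the matrix $\mathbf L$ by $(\partial_\pp^iL\psi)_i=\mathbf L\Psi$. Then
\begin{equation}\label{matrix}
\mathbf L=x^{v(L)}\bigl(\ell(L)(\eta)+o(1)\bigr),
\end{equation}
where $\eta$ now stands for the companion matrix of $\ell_\pp(P)-\lambda x^{-\mu}$.

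\begin{proposition}\label{finalfamily}
If $\pp$ is final, the solutions of $E_\pp$ form a family of type~\eqref{finaltriple} with $T=1$.
\end{proposition}

\begin{proof}
Put $z:=\lambda x^{-\mu}$. Since $\mu/\kappa=a/(a+b)$, equations~\eqref{lax} and~\eqref{matrix} give $d\Psi/d\xi=\bigl(\eta+F(\eta)+o(1)\bigr)\Psi$ at fixed $z$, after the twist by $e^{-\varphi}$. Apply Lemma~\ref{split} near each value of $z$. The system is defined on a whole disc around $z=0$, so $T=1$.
\end{proof}

At a final point $n=a$, $A=a+b$ and $\dim G=\delta$. As $T=1$, the kernel of $\pi_l$ depends only on $l$ modulo $A$. Moreover, $a$ consecutive values of $al$ modulo $A$ correspond to the $a$ clusters in consecutive directions. Therefore
\begin{equation}\label{coarse}
\text{$a$ maps $\pi_l$ with consecutive values of $al\bmod A$ give an isomorphism $V\cong G^a$.}
\end{equation}
If $a=2$ and $b=2r+1$, we can thus define
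\begin{equation}\label{defS}
S_l:=\pi_{l+r+2}\circ\bigl(\pi_l|_{\ker\pi_{l+r+1}}\bigr)^{-1}\in\operatorname{End}(G).
\end{equation}

\begin{proposition}\label{second}
In case~(2) of Proposition~\ref{twocases} there are a family of the type $(R,F,\epsilon)$ attached to $\pp_2$, and an endomorphism $S$ of its limit structure, with the following property. For each black vertex $\eta_i$, the triple $(\Phi_{\eta_i},S,T)$ is isomorphic to a triple $(G,S_l,\tau^{\pm1})$ of a family at a final point, by an isomorphism that preserves the radial forms.
\end{proposition}

\begin{proof}
Let $V$ be the solution space of $E_{\pp_2}$. Put $Z:=\lambda^{1/2}$ and $z:=Zx^{-\nu}$. As $v(H)<v(PQ^2)$, we may choose the sign of $R$ so that $\ell(Q)=R^b$.

For $z\ne0$ the dominant term of the connection is $\lambda\mathbf Q$, whose eigenvalues are asymptotic to $\pm Z^{b+2}$. Apply Lemma~\ref{split} with $m=Z^{b+2}$, and let $V^+$ be the solution space of the graded piece with sign $+$. On this piece $R(\eta)=z$. The top projections $V\to V^+$ at $\arg Z=2\pi l/(b+2)$ define $S:=S_0\in\operatorname{End}(V^+)$ by formula~\eqref{defS}. Let $T$ be the monodromy of $V^+$ in $Z$.

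By~\eqref{lax}, $H\psi=(\partial_\lambda^2\lambda-g(\lambda)^2)\psi$. Hence $\lambda\mathbf Q^2-g(\lambda)^2=\mathbf H$, up to terms of degree at most $v(Q)=v(H)-\kappa$. This remains true after a change of basis of degree zero. Factoring the left side on the piece with sign $+$, we obtain, to leading order,
\begin{equation}\label{lead}
\lambda\mathbf Q-Zg(\lambda)=\frac{\mathbf H}{2Z^b}=\frac{\epsilon}{2}\,\xi F(\eta).
\end{equation}
After a further twist by $\exp(-\int g(\lambda)Z^{-1}d\lambda)$, the equation at fixed $z$ becomes $d\Psi/d\xi=\bigl(\eta+F(\eta)+o(1)\bigr)\Psi$. By Lemma~\ref{split}, $V^+$ is a family of type $(R,F,\epsilon)$.

Now let $|z|$ be small, and apply Lemma~\ref{split} to $E_{\pp_2}$ with $D=x\partial_x$ and $m=\xi$. We get filtrations of $V$ that depend only on $\arg x$, with graded systems $E_i$ indexed by the roots of $R$. By item~(4) of the lemma, they induce filtrations of $V^+$ that are stable under $S$ and $T$. The graded pieces, with the induced $S$ and $T$, are obtained by applying the construction above to the $E_i$. By the uniqueness in item~(2), these filtrations are those of the limit structure.

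Let $\eta_i$ be black, and let $\pp_1=(\varphi_1,\kappa_1)$ be the final point below it. Put $\mu_j:=v_{\pp_j}(P)$. The system $E_i$ restricts to $E_{\pp_1}$, and also to the region of kind~(II). Between $\pp_2$ and $\pp_1$ the number $\kappa\delta_i-\nu$ is constant. So the monomial $m':=(Zx^{\kappa\delta_i-\nu})^{1/\delta_i}$ has degree $\kappa$ at each of these points, when $\lambda$ is given degree $v(P)$.

After the twist by $e^{-\varphi_1}$, use the basis $m'^{-j}(x\partial_x)^j\psi$. Formula~\eqref{matrix} holds at each of these points. It shows that the matrices of $m'^{-1}x\partial_x$, $Z^{-b}Q$ and $m'^{-1}Z^{-b}H$ have degree at most zero for every weight of $\lambda$ in $[\mu_1,\mu_2]$. Thus they have no poles in the region~(II), and their values at the centre can be computed at a generic intermediate point. There $R$ is a multiple of $\eta^{\delta_i}$ and $F=\eta/(\epsilon\delta_i-1)$.

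We may therefore apply Lemma~\ref{split} twice in the region~(II): first with $m=Z^{b+2}$, and then, using~\eqref{lead}, with $m=m'$. The second set of exponents is a regular $\delta_i$-gon. Both filtrations are flat throughout the region. By uniqueness, near one end they are the filtrations that define $G$, $S_l$ and the radial forms of the family at $\pp_1$, for a suitable $l$. Near the other end they define $\Phi_{\eta_i}$, $S$ and its radial forms. Parallel transport gives the isomorphism.
\end{proof}

\section{The shape of the tree at a final point}

Consider a family of type~\eqref{finaltriple} with $T=1$. The tree has $N=A\delta$ vertices, of which $a\delta$ are black. Black vertices have valency $b$ and white vertices have valency~$a$. An \emph{arc} of length $j\in[0,e]$ is a pair of corners $[l,l+j]$ at the same vertex. Its angle lies in $[0,b]$, so by~\eqref{congr} the angle and $j\bmod A$ determine each other. In particular, at most one arc with a given length modulo $A$ starts, or ends, at a given corner.

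Let $\psi_l$ span the line $M_l$. By Lemma~\ref{can} and Proposition~\ref{key},
\begin{equation}\label{band}
\text{for } 0\le j\le e:\qquad \phi_{l+j}(\psi_l)\ne0\iff[l,l+j]\text{ is an arc.}
\end{equation}
Let $\bar\chi=\sum\bar\chi_iz^i$ be the characteristic polynomial of $\tau$, normalized by $\bar\chi_0=1$, and let $\sum\bar h_iz^i:=1/\bar\chi$. Put $\chi=\sum\chi_iz^i:=\bar\chi(z^A)$ and $\sum h_iz^i:=1/\chi$. Define numbers $\Theta_{j,k}$ by
$$
\sum_{k\ge1}\Theta_{j,k}z^k:=\frac1{\chi(z)}\sum_{k\ge1}\chi_{j+k}z^k .
$$
They vanish unless $A\mid j+k$. Furthermore,
\begin{equation}\label{theta}
\begin{gathered}
\Theta_{j,k}=\chi_{j+k}\quad\text{if } k\le A,\\
\Theta_{j,k}=-h_{j+k}\quad\text{and}\quad\Theta_{e-j,k}=\chi_Nh_{k-j-1}\quad\text{if } j<A.
\end{gathered}
\end{equation}

\begin{lemma}\label{star}
Let $l'<l$ and $k:=l-l'$. An arc whose length $j$ satisfies $\Theta_{j,k}\ne0$ starts at $l$ if and only if an arc whose length $j'$ satisfies $\Theta_{j',k}\ne0$ ends at $l'$.
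\end{lemma}

\begin{proof}
By~\eqref{rec} we can scale the $\phi_l$ so that $\sum_i\chi_i\phi_{l+i}=0$ for all $l$.

No arc has a length $j$ with $aj\equiv-1,\dots,-(a-1)$ modulo $A$. So, by~\eqref{band}, $\psi_l$ is killed by the corresponding $a-1$ maps $\pi_{l+j}$. By~\eqref{coarse}, $\pi_l$ is injective on their common kernel. Again by~\eqref{band}, the vector $\pi_l\psi_{l+Ai}$ is killed by $u\tau^{i+1},\dots,u\tau^{i+\delta-1}$, and so it is proportional to $\tau^{-i}\pi_l\psi_l$. Hence we can scale the $\psi_l$ so that $\sum_i\chi_i\psi_{l-i}=0$ for all $l$.

Solving each of the two recurrences, we get
$$
\sum_{j=0}^e\Theta_{j,k}\,\phi_{l+j}(\psi_l)=-\phi_{l'}(\psi_l)=\sum_{j=0}^e\Theta_{j,k}\,\phi_{l'}(\psi_{l'-j}).
$$
By~\eqref{band}, each sum has at most one nonzero term.
\end{proof}

\begin{theorem}\label{trees}
We have $a=2$, say $b=2r+1$. Up to a rescaling of $z$, one of the following holds.
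\begin{enumerate}
\item $\delta=r+1$ and $\bar\chi=1+z+\dots+z^\delta$.
\item $b=3$, $\delta=5$ and $\bar\chi=1+z+z^4+z^5$.
\end{enumerate}
\end{theorem}

\begin{proof}
All the leaves are white, and their edges are exactly the edges of weight $a$. Write $b=ra+\alpha_0$ with $0<\alpha_0<a$. If we delete the leaves, the ends of the remaining tree are black; we call them \emph{tips}. A tip carries $r$ leaves and one edge of weight $\alpha_0$, so its corners are $t,t+1,\dots,t+r$. We call $t$ a \emph{position} of the tip.

The arcs starting at $t$, and those ending at $t+r$, have lengths $0,\dots,r$ and $e$. The arcs ending at $t$, and those starting at $t+r$, have lengths $0$ and $e-r,\dots,e$. The nonzero angles of the latter are congruent to $\alpha_0$ modulo $a$. We root the tree at a tip.

\smallskip
\emph{Step 1: $a=2$.} Let $[l,l+j]$ be an arc with $j<A$. Apply Lemma~\ref{star} to the complementary arc $[l+j,l+e]$, with $k=j+1$. Since $\Theta_{e-j,j+1}=\chi_N\ne0$, we obtain
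\begin{equation}\label{back}
\parbox{0.8\textwidth}{if an arc of length less than $A$ starts at $l$, then an arc with the same angle starts at $l-1$.}
\end{equation}
In particular, if $t$ is a position, then arcs with angles $a,2a,\dots,ra$ start at $t-1$. So $t-1$ is not the last corner of a tip.

Let $\eta_0$ be a black vertex that has grandchildren, all of which are tips. By what we have just seen, $\eta_0$ is not the root, and each of its children has at most one child. So every branch hanging from $\eta_0$ is a leaf or a \emph{broom}, that is, a white vertex followed by a tip with its leaves. A broom is an arc of length $r+2<A$ and angle $a-\alpha_0$.

If a broom occupies the angles $[0,a-\alpha_0]$ at $\eta_0$, then there are corners at the angles $a,\dots,ra$. The intervals $[a-\alpha_0,a]$ and $[ra,b]$ are adjacent to the broom and have length $\alpha_0<a$, so they contain no leaves. One of them does not contain the edge towards the root, and so it is filled by brooms. Hence $a-\alpha_0$ divides $\alpha_0$. Therefore $a-\alpha_0=1$, and there are $a$ consecutive brooms.

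The second of these brooms starts just after the last corner of a tip. By~\eqref{back}, $\alpha_0=1$, and so $a=2$. The two consecutive brooms force corners at all angles. Thus $\eta_0$ carries $2r$ brooms. The branch formed by $\eta_0$, its white parent and these brooms will be called a \emph{fan}. It is an arc of length $(r+1)A-(r+1)$.

\smallskip
\emph{Step 2: distances between tips.} Now $A=2r+3$. Apply Lemma~\ref{star} to the second of two consecutive brooms, with $k=r+1$. Then $l'$ is a position, and $\Theta_{e-r,r+1}\ne0$. Hence $\bar\chi_1\ne0$, and so $\bar h_1\ne0$.

Call $D>0$ a \emph{distance} if it is the difference of two positions. Applying Lemma~\ref{star} to these two positions and using~\eqref{theta}, we find $h_{D+j}=h_{D-j-1}=0$ for $1\le j\le r$. That is,
\begin{equation}\label{dist}
\bar h_i=0\quad\text{if}\quad D-iA\in[-r,-1]\cup[2,r+1]\text{ for some distance $D$.}
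\end{equation}
In particular, if $2\le i\le r+1$ and $(2i-1)(r+2)$ is a distance, then $\bar h_i=0$.

If a fan hangs from the root, the tree is a star with $2r+1$ brooms. Then $\delta=r+1$, all positive multiples of $r+2$ are distances, and $\bar h_2=\dots=\bar h_\delta=0$. This is case~(1).

\smallskip
\emph{Step 3: the vertices carrying fans.} Otherwise there is a black vertex, different from the root, whose branches are leaves, brooms and at least one fan. Take any such vertex. Its branches have total weight $2r$, so at least two of them are not leaves.

Choose two of these, separated only by $i$ leaves, such that $f\ge1$ of the two are fans. Then $i\le r-1$, and $r+2+i+f$ is a distance. Since $\bar h_1\ne0$, condition~\eqref{dist} forces $i=r-1$ and $f=2$. So the vertex carries a fan, $r-1$ leaves and another fan.

Apply Lemma~\ref{star} to the second fan, with $k=r+1$. Then $l'$ is the last corner of a tip, and we obtain $\bar\chi_{r+1}=0$. Suppose $r\ge2$. The distances within a fan give $\bar h_2=\dots=\bar h_r=0$, and the distance $A+(2r-1)(r+2)$ gives $\bar h_{r+1}=0$. But then $\bar\chi_{r+1}=(-\bar h_1)^{r+1}\ne0$. Therefore $r=1$, $\bar\chi_2=0$ and $\bar h_2\ne0$. By~\eqref{dist}, the numbers $4$, $7$ and $9$ are not distances.

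\smallskip
\emph{Step 4: the case $b=3$.} A black vertex that is not a tip carries two branches, so branches can be written as binary trees. Let $\cB_0$ be the broom, $\cB_1:=(\cB_0,\cB_0)$ and $\cB_2:=(\cB_1,\cB_1)$. By Step~3 these are the only branches of height at most $2$. Suppose that, in $(\cB,\cB')$, the last tip of $\cB$ has depth $j$ in $\cB$ and the first tip of $\cB'$ has depth $j'$ in $\cB'$. Then these tips are at distance $3+j+j'$.

The tips of $\cB_2$ have positions $0,3,8,11$. If $\cB_2$ hung from the root, $4$ would be a distance. In $(\cB_2,\cB_j)$ the next tip is at $16+j$, which forces $j=0$. Lemma~\ref{star} is invariant under reflection of the tree. So the only branches of height $3$ are $\cB_3:=(\cB_2,\cB_0)$ and its mirror image.

Suppose that there is a branch of height $4$. After a reflection, it consists of $\cB_3$, with tips at $0,3,8,11,16$, and a branch $\cB'$ of height at most $3$. Lemma~\ref{star} with $(l',l)=(3,15)$ gives $\bar h_3\ne0$, so $14$ is not a distance. With $(l',l)=(15,17)$ it gives $\bar\chi_4\ne0$, because $\cB_2$ is the arc $[-3,15]$.

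Let $j$ be the depth of the tip of $\cB'$ nearest to $\cB_3$. If $\cB'$ precedes $\cB_3$, this tip is at $-6-j$. The values $j=0,1,2,3$ produce the distances $9,7,14,9$, where for $j=2$ we use the tip at $-11$. If $\cB'$ follows $\cB_3$, the tip is at $20+j$. The values $j=0,2,3$ produce the distances $4,9,7$, where for $j=2$ we use the tip at $25$. So $\cB'$ follows $\cB_3$, and it is $(\cB_0,\cB_2)$ or $\cB_1$.

No arc of length congruent to $3$ modulo $5$ starts at the first corner of a tip, or ends at its last corner. We use this in Lemma~\ref{star}.
\begin{itemize}
\item[-] If $\cB'=(\cB_0,\cB_2)$, there are tips at $16$, $21$ and $26$. Taking $l'=14$, the end of the fan $[6,14]$, we get $\Theta_{8,2}=\Theta_{8,7}=\Theta_{8,12}=0$.
\item[-] If $\cB'$ is the fan $[19,27]$, then $l=19$ and $l'=17,12$ give $\Theta_{8,2}=\Theta_{8,7}=0$. Arcs of length $e-6$ end at $-1$ and at $7$. The pair $(l',l)=(-1,11)$ gives $\Theta_{e-6,12}=0$, and then the pair $(7,19)$ gives $\Theta_{8,12}=0$.
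\end{itemize}
In both cases $\bar\chi_2=\bar\chi_3=\bar\chi_4=0$, a contradiction.

So $\cB_3$ or its mirror image hangs from the root, and the tree consists of three fans around a black vertex. Then $\delta=5$, and the positions are the integers congruent to $0$ or $3$ modulo $8$. The distances $19$, $24$ and $29$ give $\bar h_4=\bar h_5=\bar h_6=0$. Rescale $z$ so that $\bar h_1=-1$. Then $\bar h_2=1$, and inverting the series gives $0=\bar\chi_6=(1+\bar h_3)^2$. So $\bar h_3=-1$ and $\bar\chi=1+z+z^4+z^5$.
\end{proof}

\begin{proposition}\label{simple}
We have $\delta\ge2$, and the following assertions hold for every $l$.
\begin{enumerate}
\item $\bar\chi_1\ne0$ and $\bar\chi_{\delta-1}\ne0$.
\item If $\delta\ge3$, $u$ is radial, $0<|j|<\delta$ and $c\ne0$, then $u+cu\tau^j$ is not radial.
\item $G$ is a simple module over the algebra generated by $S_l$ and $\tau$.
\item For given $b$, every isomorphism between two such modules preserves the radial forms.
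\end{enumerate}
\end{proposition}

\begin{proof}
Item~(1) is clear. For~(2), reduce the powers of $z$ modulo $\bar\chi$. In the first case of Theorem~\ref{trees} each remainder has $1$ or $\delta$ terms. In the second case $z^8\equiv1$, and the remainders of $z^5$, $z^6$ and $z^7$ have three terms.

Call the vectors $\pi_l\psi_{l+Ai}\sim\tau^{-i}\pi_l\psi_l$ \emph{radial}. Each of them spans the kernel of $\delta-1$ consecutive radial forms, and each is cyclic for $\tau$. The entries of $S:=S_l$ between radial forms and radial vectors are the numbers $\phi_{l''}(\psi_{l'})$ with $l'\equiv l$ and $l''\equiv l+r+2$ modulo $A$. By~\eqref{band}, $S$ kills the radial vector of $l'$ if no arc of angle $1$ starts at $l'$. It kills the radial form of $l''$ if no such arc ends at $l''$.

For the star the corners repeat with period $r+2$, and $A\equiv-1$ modulo $r+2$. So the nonzero map $S$ kills $\delta-1$ consecutive radial vectors and $\delta-1$ consecutive radial forms. Hence $S$ is the tensor product of a radial vector and a radial form. This proves~(3) and~(4) for the star.

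For the other tree, $S$ kills two consecutive radial vectors and two consecutive radial forms $u$, $u\tau$. After a shift by a multiple of $8$ we may assume $l\equiv1$ modulo~$5$. By~\eqref{band}, the arcs $[-4,19]$, $[1,24]$ and $[6,14]$ give an invertible $3\times3$ submatrix of $S$. So the kernel of $S$ on $G^*$ is exactly $U:=\langle u,u\tau\rangle$. Since $U\cap U\tau=\CC u\tau$, item~(4) follows.

A submodule of $G^*$ of codimension at least $2$ meets $U$ trivially, because $u$ is cyclic. So $S$ is bijective on it. Then it annihilates a radial vector, and hence it is zero. Thus every proper nonzero submodule of $G^*$ has codimension $1$. The same holds for $G$. Taking annihilators, and using $\delta=5$, we obtain~(3).
\end{proof}

\section{The descent is unbranched}

\begin{proposition}\label{nosecond}
Case~(2) of Proposition~\ref{twocases} does not occur.
\end{proposition}

\begin{proof}
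Take the family of Proposition~\ref{second}. Now $A$, $n$, $N$, $e$ and the tree refer to $\pp_2$, and $n\ge2$. Regard the $M_l$ and the $\Phi_{\eta(l)}$ as modules over the algebra generated by $S$ and $T$. They are simple by Propositions~\ref{second} and~\ref{simple}, and the maps $\can_l$ are module homomorphisms. By~\eqref{rec} and Proposition~\ref{key}, for each $l$ there is a relation
\begin{equation}\label{relation}
\sum_{i=0}^{N/A}c_i\,u_{l+Ai}T^{-ni}\can_{l+Ai}=0,\qquad c_0\,c_{N/A}\ne0 .
\end{equation}
In any tree with at least two vertices, some vertex is adjacent to a leaf and has at most one neighbour that is not a leaf. We show that such a vertex can be neither black nor white.

\smallskip
\emph{White leaves.} Suppose that a white leaf, of multiplicity $\delta'$ in $R$, lies between the corners $l$ and $l+1$ of a black vertex of multiplicity $\delta$. Restrict~\eqref{relation} to $M_{l+1}$. Only corners at this vertex contribute. By Schur's lemma their maps $\can$ are proportional on $M_{l+1}$, and the last one is nonzero.

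By~\eqref{index} we get $u_lf(T^{-1})=0$, where $f$ is a polynomial whose exponents have the form $\alpha/A$, with $\alpha$ the angle from $l$ to a corner. The angle from $l$ to $l+N$ is $A(\delta-\delta')$, so $\deg f=\delta-\delta'$. Since $u_l$ is cyclic, $\delta'=0$ and $f$ is a multiple of the characteristic polynomial of $T^{-1}$. Thus every white leaf has valency $n$. Moreover, by Proposition~\ref{simple}(1), there is a corner at angle $A$ from $l$.

Suppose that at most one neighbour of this black vertex is not a leaf, and let $l$ be the corner before its first leaf. Among the angles smaller than $A\delta$, corners occur only at multiples of $n$ and at the valency $A\delta-n$, which is at least $n$. As $A<A\delta$ and $n\nmid A$, we must have $A=A\delta-n>n$. But then $n=A(\delta-1)\ge A$, a contradiction. In particular, the tree has more than two vertices.

\smallskip
\emph{Black leaves.} We claim that if $\eta(l)$ or $\eta(l+1)$ is a leaf, of multiplicity $\delta$, then there is an isomorphism $\Phi_{\eta(l)}\cong\Phi_{\eta(l+1)}$ under which $u_{l+1}\sim u_lT^\delta$.

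Assume that $\eta(l)$ is a leaf, and restrict~\eqref{relation} to $M_l$. The only corners that contribute are $l$, $l+N$ and, if $A=1$, also $l+e$. Let $\delta''$ be the multiplicity of $\eta(l+1)$. By~\eqref{index},
$$
u_l\,(1+cT^{n-\delta})=u_{l+1}T^{-\delta''}\iota ,
$$
where $\iota\colon\Phi_{\eta(l)}\to\Phi_{\eta(l+1)}$ is a homomorphism and $c=0$ unless $A=1$. If $A=1$, then $0<\delta-n<\delta$ and $\delta\ge3$. The left side is nonzero, so $\iota$ is an isomorphism. By Proposition~\ref{simple}(4) the right side is radial, and by Proposition~\ref{simple}(2) we get $c=0$. If $\eta(l+1)$ is a leaf, restrict~\eqref{relation} to $M_{l+1}$ instead and argue in the same way. This proves the claim.

Now suppose that the neighbours of a white vertex of multiplicity $\delta'$ are $k\ge1$ leaves and one further vertex. Let $l+1,\dots,l+k$ be the corners of these leaves, so that $l$ and $l+k+1$ lie at the further vertex. By the claim all these neighbours have the same multiplicity $\delta$, and by Schur's lemma $u_{l+k+1}\sim u_lT^{(k+1)\delta}$.

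On the other hand, the angle from $l$ to $l+k+1$ is $n-A\delta'-k(A\delta-n)$. So~\eqref{index} gives $u_{l+k+1}\sim u_lT^{k\delta+\delta'}$. Hence $T^{\delta-\delta'}$ is scalar on $\Phi_{\eta(l)}$, where $0<\delta-\delta'\le\delta$. As $T$ is cyclic there, its characteristic polynomial is a binomial. This contradicts Proposition~\ref{simple}(1).
\end{proof}

\begin{proof}[Proof of Theorem~A]
The existence statements are proved in Section~6. For the rest we may assume~\eqref{standing}. By Propositions~\ref{descent} and~\ref{finalfamily} and Theorem~\ref{trees}, we have $a=2$. By Propositions~\ref{twocases} and~\ref{nosecond}, an unbranched descent leads from the top to a final point $(\varphi,\kappa)$. There $\delta=d$, and Theorem~\ref{trees} gives the list of orders.

Suppose that $P$ has rational coefficients. By the last paragraph of the proof of Proposition~\ref{descent}, the exponents of $\varphi$ are integers. Since the descent is unbranched, $\nu=d(\kappa-1)$. At the final point this gives $\kappa=N/(N-1)$, with $N=p+q$. The monomial $\eta^{p-j}$ can occur in $\ell(P)$ only if $j\kappa\in\ZZ$, which is impossible for $0<j\le p<N-1$. So $\ell(P)$ is a multiple of $\eta^p$. This is a contradiction, because $\ell(P)$ has simple roots and $p\ge2$.
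\end{proof}

\begin{proof}[Proof of Corollary~B]
Let $P,Q\in W$ with $[P,Q]=1$. After a linear automorphism of $W$, both have positive order and constant leading coefficient.

While both orders are positive and one divides the other, lower the larger one by subtracting a multiple of a power of the other operator. This changes neither the commutator nor the subalgebra generated. As long as both orders are positive, the leading coefficients remain constant, as the top term of the commutator shows.

By Theorem~A(2), the process ends with an operator of order zero, say $P=f(X)$. Then $Q=-f'(X)^{-1}Y+g(X)$. Since $Q\in W$, the polynomial $f$ is linear, and so $P$ and $Q$ generate $W$. Injectivity holds because $W$ is simple.
\end{proof}

\section{Examples}

\begin{example}
Let $k\ge2$, and define $U_j\in W^{(1)}$ by
$$
U_0:=1,\qquad U_{j+1}:=-\frac1{2X}\bigl(Y^kU_j+jU_{j-1}\bigr).
$$
Set
$$
P:=Y-U_2,\qquad Q:=X+k\sum_{i=0}^{k-1}\binom{k-1}{i}\Bigl(\int_0^1(t^2-1)^i\,dt\Bigr)Y^{k-1-i}U_{2i+1}.
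$$
Since $\ord U_j=jk$, the orders of $P$ and $Q$ are $2k$ and $k(2k-1)$.

To see that $[P,Q]=1$, let $f:=X(z^2+\lambda)+\int_0^z(t^2+\lambda)^k\,dt$ and $M:=K[X^{\pm1},\lambda,z]e^f$, with $Y$ acting as $\partial_X$. Since $Ye^f=(z^2+\lambda)e^f$, the elements $z^je^f$ form a basis of $M$ over $W^{(1)}$. The map $\partial_z$ is $W^{(1)}$-linear, and
$$
\partial_z(z^je^f)=2Xz^{j+1}e^f+Y^kz^je^f+jz^{j-1}e^f .
$$
So $M/\partial_zM$ is free on the class $\psi$ of $e^f$, and the class of $z^je^f$ is $U_j\psi$. It follows that $\lambda\psi=P\psi$ and $\partial_\lambda\psi=Q\psi$. The operators $\lambda$ and $\partial_\lambda$ commute with $W^{(1)}$. Hence $[P,Q]\psi=(\partial_\lambda\lambda-\lambda\partial_\lambda)\psi=\psi$.
\end{example}

\begin{example}
For $k\in\ZZ$ and $f\in\QQ(t)$, let $\langle k;f\rangle:=X^{-k}f(XY-k/2)$, an element of the division ring of fractions of $W$. Then
\begin{equation}\label{prod}
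\langle k;f\rangle\langle j;g\rangle=\bigl\langle k+j;\ f(t-j/2)\,g(t+k/2)\bigr\rangle .
\end{equation}
Put
\begin{align*}
L_0&:=\langle 8;\ t(t^2-1)(t^2-9)\rangle, & L_1&:=\langle 3;\ 6t^2-\tfrac72\rangle,\\
L_2&:=\Bigl\langle -2;\ \frac{12}{t}\Bigr\rangle, & L_3&:=\Bigl\langle -7;\ \frac{-24}{(t^2-\frac14)(t^2-\frac{25}4)}\Bigr\rangle .
\end{align*}
For $0\le j\le3$ let $P_j:=\sum_{i=0}^jL_iL_{j-i}$ and $Q_j:=\sum_{i=0}^jL_iP_{j-i}$. All the denominators cancel in these sums. For instance,
\begin{gather*}
P_2=\langle6;\ 60t^4-300t^2+100\rangle,\qquad P_3=\langle1;\ 96t\rangle,\\
Q_3=\langle9;\ 576t^6-10800t^4+41724t^2-19565\rangle .
\end{gather*}
Put also $Q_4:=\langle4;\ 1080t^3-1800t\rangle$ and $Q_5:=432X$. Then $P:=\sum P_j$ and $Q:=\sum Q_j$ are elements of $W^{(1)}$ of orders $10$ and $15$.

The sum $\sum_{i+j=n}[P_i,Q_j]$ vanishes for $n\le3$, because the square and the cube of $\sum L_i$ commute. It also vanishes for $n=4,5,6,7$. By~\eqref{prod}, these are four polynomial identities in $t$, of degrees at most $12$, $9$, $6$ and $3$, which are checked by direct substitution. Therefore $[P,Q]=[P_3,Q_5]=96\cdot432$, and it remains to divide $Q$ by this constant.

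The leading coefficients of the $P_j$ and the $Q_j$ are those of Birch's polynomials~\cite{BCHS}
$$
t^{10}+12t^7+60t^4+96t\qquad\text{and}\qquad t^{15}+18t^{12}+144t^9+576t^6+1080t^3+432 .
$$
\end{example}

\begin{remark}
The commutative analogue of Theorem~A(1) is false. Let $f$ and $g$ be polynomials of degrees $p$ and $q$ such that $qf'g-pfg'$ is a nonzero constant; there is such a pair for every weighted tree with the valencies of Section~4. With $x=t^{p+q-1}$, the functions $t^pf(y/t)$ and $t^qg(y/t)$ have nonzero constant Jacobian in $(x,y)$. The restrictions of Section~4 are thus specific to differential operators, and our argument does not settle the plane Jacobian conjecture.
\end{remark}

\end{document}
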